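\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[An Alon--Boppana theorem]{An Alon--Boppana theorem for non-backtracking spectra and resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove lower bounds of Alon--Boppana type for non-backtracking matrices of irregular graphs and for resonances of Schottky surfaces. For the Erd\H{o}s--R\'enyi graph of mean degree $\alpha>1$, a positive proportion of the non-backtracking eigenvalues lie near $\sqrt\alpha$. This proves a conjecture of Bordenave, Lelarge and Massouli\'e. For every covering of degree $n$ of a metric graph or a Schottky surface with Poincar\'e exponent $\delta$, at least $cn$ zeros of the zeta function lie near $[\delta/2,\delta]$. The proofs use a Laplacian whose weights are matched to the edge lengths.
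\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $G=(V,E)$ be a finite graph, possibly with loops and multiple edges. Here $E$ is the set of directed edges, $\bar e$ is the reverse of $e$, and $E_v$ is the set of edges with origin $v$. The non-backtracking matrix $B$ is indexed by $E$. Its entry $B(e,f)$ is $1$ if $f$ starts where $e$ ends and $f\neq\bar e$, and is $0$ otherwise. We list its eigenvalues with algebraic multiplicity so that $|\lambda_1|\ge|\lambda_2|\ge\cdots$, and we ask how small $|\lambda_2|$ can be. For regular graphs, Ihara's formula reduces this to a question on the adjacency matrix. For irregular graphs there is no such reduction. The following upper bound underlies the spectral method for community detection proposed in \cite{K+}.

\begin{theorem}[Bordenave--Lelarge--Massouli\'e \cite{BLM}]\label{blm}
For the Erd\H{o}s--R\'enyi graph $G(n,\alpha/n)$ with $\alpha>1$, with probability tending to one,
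\[
\lambda_1=\alpha+o(1),\qquad |\lambda_2|\le\sqrt\alpha+o(1).
\]
\end{theorem}

It is conjectured in \cite{BLM} that also $|\lambda_2|\ge\sqrt\alpha-o(1)$. The lower bounds proved there concern singular values of powers of $B$. The edge $\sqrt\alpha$ is also predicted by the cavity computation in \cite{SKZa}. For adjacency matrices, such lower bounds follow from the continuity of the spectral measure under local convergence, as in Greenberg's theorem \cite{Gre}. That argument does not apply to $B$, which is far from normal. For instance, $B$ is nilpotent on every finite tree.

We say that finite graphs $G_n=(V_n,E_n)$ \emph{converge} to a random rooted tree $(T,o)$ if, for every $k$, the ball of radius $k$ about a uniformly chosen vertex converges in law to that about $o$, and
\[
\frac1{|V_n|}\sum_{v\in V_n}\deg(v)^k\longrightarrow\mathbb E\deg(o)^k<\infty .
\]
This convergence is metrizable. The branching number $\br(T)$ is the supremum of those $\rho$ for which there is a non-zero flow $\theta$ from $o$ to infinity with $\theta(e)\le\rho^{-|e|}$, where $|e|$ is the distance from $o$ to the far end of $e$ (see \cite{LP}). With $S_k$ the sphere of radius $k$ about $o$, put
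\[
\beta=\operatorname*{ess\,sup}\br(T),\qquad \omega=\liminf_{k\to\infty}(\mathbb E|S_k|)^{1/k}.
\]
Then $\beta\le\omega$. Our first result, proved in Section 3, is deterministic.

\begin{theorem}\label{main1}
Suppose that $G_n$ converges to $(T,o)$, with $\beta>1$ and $\omega<\infty$. For every $\varepsilon>0$ there is $c>0$, depending only on $\varepsilon$ and the law of $(T,o)$, such that for all large $n$ at least $c|V_n|$ non-backtracking eigenvalues of $G_n$ lie within distance $\varepsilon$ of the interval $[\sqrt\beta,\sqrt\omega]$.
\end{theorem}

For Galton--Watson trees the interval is a single point, and the conjecture follows.

\begin{corollary}\label{er}
Let $\alpha>1$ and $\varepsilon>0$. There is $c>0$ such that, with probability tending to one, at least $cn$ non-backtracking eigenvalues of $G(n,\alpha/n)$ lie within distance $\varepsilon$ of $\sqrt\alpha$. In particular, $|\lambda_2|\to\sqrt\alpha$ in probability.
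\end{corollary}

We also consider coverings of a fixed space $X$ with free fundamental group. We let $X$ be one of the following:
\begin{itemize}
\item[(a)] a finite connected graph with arbitrary positive edge lengths, with all degrees at least $2$ and some degree at least $3$;
\item[(b)] a Schottky surface $\Gamma\backslash\mathbb H^2$, with $\Gamma$ of rank at least $2$.
\end{itemize}
Let $\delta$ be the Poincar\'e exponent of $\pi_1(X)$ acting on the universal cover. The zeta function of a finite covering $G$ of $X$ is, in the respective cases,
\[
Z_G(s)=\prod_{\gamma}\bigl(1-e^{-s\ell(\gamma)}\bigr),\qquad
Z_G(s)=\prod_\gamma\prod_{m\ge0}\bigl(1-e^{-(s+m)\ell(\gamma)}\bigr).
\]
Here $\gamma$ runs over the oriented primitive closed geodesics of $G$, and $\ell(\gamma)$ is the length. These functions extend to entire functions. For a graph with unit lengths, $Z_G(s)=\det(I-e^{-s}B)$. For a surface, the zeros with $\re s>0$ are the resonances of the Laplacian in that half-plane (\cite[Chapter 10]{Bo}). We call a sequence of coverings of degrees $n_j$ \emph{tree-like} if every non-trivial element of $\pi_1(X)$ fixes $o(n_j)$ points in the monodromy action. The next theorem is proved in Section 4.

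\begin{theorem}\label{main2}
Let $X$ be as in {\rm(a)} or {\rm(b)}, and let $\varepsilon>0$. There is $c=c(X,\varepsilon)>0$ with the following properties.
\begin{enumerate}
\item For every covering $G$ of finite degree $n$, at least $cn$ zeros of $Z_G$ lie within distance $\varepsilon$ of $[\delta/2,\delta]$.
\item For every tree-like sequence $G_j$ and all large $j$, at least $cn_j$ zeros of $Z_{G_j}$ lie within distance $\varepsilon$ of $\delta/2$.
\end{enumerate}
\end{theorem}

For graphs with unit lengths, Angel, Friedman and Hoory \cite{AFH} showed that the non-backtracking operator of the universal cover has spectral radius $e^{\delta/2}$. Bordenave \cite{Bor} proved that the new eigenvalues of a random covering have modulus at most $e^{\delta/2}+o(1)$ with high probability. Part (1) is the non-backtracking analogue of Greenberg's theorem, and shows that no sequence of coverings of growing degree does better.

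For surfaces, Calder\'on, Magee and Naud \cite{CMN}, improving \cite{MN}, proved that with high probability a random covering has no new resonances in a given compact subset of $\{\re s>\delta/2\}$. The value $\delta/2$ was expected to be optimal in view of the conjecture of Jakobson and Naud \cite{JN} on the essential spectral gap. Theorem \ref{main2} proves that it is optimal. Part (2) also applies to the congruence coverings of a Schottky subgroup of ${\rm SL}_2(\mathbb Z)$. For these, Jakobson, Naud and Soares \cite{JNS} found new resonances with $\re s\ge\delta-3/4-\varepsilon$ when $\delta>3/4$. We do not prove the conjecture of \cite{JN} itself, which concerns high frequencies on a fixed surface. Nor do we prove that the empirical distribution of the eigenvalues converges.

Our method starts from the weighted cogrowth formula of Jaerisch and Matsuzaki \cite{JM}. To edge lengths on a free group and an exponent $s$, they attach the Laplacian for which the $s$-th powers of the exponentiated Busemann functions are eigenfunctions. They show that the eigenvalue, along the curve of lengths and exponents giving the same Laplacian, turns back exactly at $s=\delta/2$. They also solve the same eigenvalue equations by means of the Green function. Thus for $s<\delta/2$ the equations have a second solution, different from the geometric one. In Section 2 we show that the discrepancy between the two solutions makes the zeta function exponentially \emph{small} at real $s<\delta/2$. This is incompatible with analytic continuation from $\re s>\delta/2$ unless there are many zeros. Since only an upper bound for a determinant is needed, no control of small singular values is required.

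For graphs, the matched Laplacian is a variant of the Bethe Hessian of \cite{SKZb}, and Lemma \ref{bass} is a form of the Ihara--Bass formula in \cite{WF}. The threshold in Lemma \ref{second} is that of reconstruction on trees \cite{EKPS}. Bounding determinants from above through local limits is a familiar device, used for example in \cite{Lyo}.

\section{An estimate of the determinant}

To treat graphs and surfaces together, we allow operators as weights. Fix a finite set of labels with an involution $a\mapsto\bar a$. Fix also separable Hilbert spaces $H_a=H_{\bar a}$ and trace class operators $K(a,b):H_b\to H_a$ with $K(b,a)=K(a,b)^*$. In this section, the directed edges of every graph are labelled compatibly with the involution, and convergence refers to labelled balls.

For an edge $e$ with label $a$, put $H_e=H_a$. If $e\ne f$ have the same origin and labels $a,b$, put $K(e,f)=K(a,b)$. For all other pairs put $K(e,f)=0$. This defines a self-adjoint block matrix $K=\bigoplus_vK_v$, where $K_v$ acts on $\bigoplus_{e\in E_v}H_e$ and has zero diagonal blocks. Its trace norm satisfies $\|K_v\|_1\le C\deg(v)^2$. We assume that there is $\kappa\in(0,1]$ such that, at all vertices of all graphs considered,
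\begin{equation}\label{gram}
I+K_v\ge\kappa I .
\end{equation}
Put $(J\varphi)(e)=\varphi(\bar e)$ and $L=JK$. For one label, $H_a=\mathbb C$ and $K(a,a)=z\in(0,1)$, we have $L=zB$, and (\ref{gram}) holds with $\kappa=1-z$.

In a rooted tree $(T,o)$, the children of an edge $e$ directed away from $o$ are the edges $f\ne\bar e$ starting where $e$ ends. An \emph{expanding field} is a family of bounded operators $\Xi_e\ge0$ on $H_e$, indexed by the edges directed away from $o$, with two properties. First, there are $\rho>1$ and $S<\infty$ such that for every $e$
\begin{equation}\label{field}
\sum_{f}K(\bar e,f)\,\Xi_f\,K(f,\bar e)\ge\rho\,\Xi_e,\qquad\sum_f\|\Xi_f\|\le S,
\end{equation}
where $f$ runs over the children of $e$. Second,
\begin{equation}\label{split}
\sum_{e,f\in E_o}\tr\bigl(K(e,f)\,\Xi_f\,K(f,e)\,\Xi_e\bigr)>0 .
\end{equation}
The aim of this section is the following estimate.

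\begin{theorem}\label{det}
Suppose that $G_n$ converges to $(T,o)$, and that $(T,o)$ has an expanding field with positive probability. Then the operators $L_n$ of $G_n$ satisfy
\[
\limsup_{n\to\infty}\frac1{|V_n|}\log|\det(I-L_n)|<0 .
\]
\end{theorem}

Let $w_m(v)$ be the number of walks of length $m$ from $v$. Note that $\deg(v)^2\le w_3(v)$ and $w_m(v)^2\le w_{3m}(v)$. We call a function $\Phi(G,v)$ \emph{local} if it depends only on a ball of fixed radius about $v$, and $|\Phi(G,v)|\le Cw_m(v)$ for some constants $C,m$.

\begin{lemma}\label{local}
If $G_n$ converges to $(T,o)$ and $\Phi$ is local, then the average of $\Phi(G_n,v)$ over $v\in V_n$ converges to $\mathbb E\,\Phi(T,o)$.
\end{lemma}

\begin{proof}
Let $(X_i)$ be the simple random walk, for which $\deg$ is a stationary measure. By H\"older's inequality,
\[
\sum_vw_m(v)^2=\sum_v\deg(v)\,\mathbb E_v\prod_{i=1}^{2m-1}\deg(X_i)\le\sum_v\deg(v)^{2m}.
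\]
Hence $\Phi$ at a uniform vertex is uniformly integrable. It also converges in law.
\end{proof}

We now introduce the matched Laplacian. Let $\mathcal E$ be the Hilbert space of square summable $\varphi$ with $\varphi(e)=\varphi(\bar e)\in H_e$, where each pair $\{e,\bar e\}$ is counted once in the norm. Let $R:\mathcal E\to\bigoplus_{e\in E}H_e$ be the inclusion. Then $R^*R=2I$ and $RR^*=I+J$. Write $R_v\varphi=\varphi_v$ for the restriction of $\varphi$ to $E_v$. For $t\in[0,1]$ put
\[
Q_v=I+tK_v\ge\kappa I,\qquad Q=\bigoplus_vQ_v,\qquad M_t=R^*Q^{-1}R-I .
\]
The operator $M_t$ is self-adjoint with spectrum in $[-1,2/\kappa]$, even if the degrees are unbounded, and $M_0=I$.

\begin{remark}
On a metric tree, take $K(e,f)=e^{-s(\ell(e)+\ell(f))/2}$. Then $M_1$ annihilates the $s$-th power of every exponentiated Busemann function, evaluated at the midpoints of the edges. In this sense $M_1$ is the Laplacian of \cite{JM}, transferred from vertices to edges.
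\end{remark}

\begin{lemma}\label{bass}
For a finite graph, $\det(I-L)=\det(I+K)\det M_1$.
\end{lemma}

\begin{proof}
For $t=1$ we have $M_1=I-R^*KQ^{-1}R$. Hence
\[
\det M_1=\det\bigl(I-(I+J)KQ^{-1}\bigr)=\det(I-JK)/\det Q .\qedhere
\]
\end{proof}

We will use two standard facts on bounded operators. If $A$ is positive and invertible on a direct sum, and $P$ is the projection onto a summand, then
\begin{equation}\label{schur}
\min\{\langle A\varphi,\varphi\rangle\mid P\varphi=x\}=\langle(PA^{-1}P^*)^{-1}x,x\rangle .
\end{equation}
If moreover $Y\ge0$, then
\begin{equation}\label{wood}
(A^{-1}+Y)^{-1}=A-AY^{1/2}(I+Y^{1/2}AY^{1/2})^{-1}Y^{1/2}A .
\end{equation}

Now let $(T,o)$ be a locally finite rooted tree, and fix $t$. For $v\ne o$, let $e(v)$ be the edge directed away from $o$ and ending at $v$. Put
\[
q_v(\varphi)=\langle Q_v^{-1}\varphi_v,\varphi_v\rangle-\|\varphi(e(v))\|^2 .
\]
The diagonal blocks of $Q_v$ are identities, so $q_v\ge0$ by (\ref{schur}). Moreover,
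\begin{equation}\label{energy}
\langle M_t\varphi,\varphi\rangle=\langle Q_o^{-1}\varphi_o,\varphi_o\rangle+\sum_{v\ne o}q_v(\varphi).
\end{equation}
Thus $M_t\ge0$ on a tree. For $e\in E_o$, let $T_e$ be the set of vertices separated from $o$ by $e$. For $\eta\ge0$, define a bounded operator $Y^\eta_e\ge0$ on $H_e$ by
\[
\langle Y_e^\eta x,x\rangle=\inf_\varphi\sum_{v\in T_e}\bigl(q_v(\varphi)+\eta\|\varphi(e(v))\|^2\bigr),
\]
the infimum being over finitely supported $\varphi$ with $\varphi(e)=x$. Put
\[
Y^\eta=\bigoplus_{e\in E_o}Y^\eta_e,\qquad X^\eta=Y^\eta(I+Y^\eta)^{-1},\qquad
\Theta_t=\frac{t\,\tr(K_oX^0K_oX^0)}{1+\|K_o\|}\ge0 .
\]
By (\ref{schur}) and (\ref{energy}), for $\eta>0$ the Green function at the root is
\begin{equation}\label{green}
\mathcal G^\eta:=R_o(M_t+\eta)^{-1}R_o^*=(Q_o^{-1}+Y^\eta)^{-1}.
\end{equation}
The geometric solution corresponds to $Y=0$. The next lemma shows that any departure from it acts with a definite sign.

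\begin{lemma}\label{sign}
For every $\eta>0$,
\[
\tr(Q_o^{-1}K_o)-\tr(\mathcal G^\eta Q_o^{-1}K_oQ_o^{-1})\le-\Theta_t .
\]
\end{lemma}

\begin{proof}
We drop the indices $o$ and $\eta$, and put $N=X^{1/2}KX^{1/2}$. Then
\[
I+Y^{1/2}QY^{1/2}=(I+Y)^{1/2}(I+tN)(I+Y)^{1/2},
\]
so $I+tN$ is positive and invertible. By (\ref{wood}) and (\ref{green}),
\[
Q^{-1}-Q^{-1}\mathcal GQ^{-1}=X^{1/2}(I+tN)^{-1}X^{1/2}.
\]
The left side of the assertion is therefore
\[
\tr\bigl(N(I+tN)^{-1}\bigr)=\tr N-t\tr\bigl(N^2(I+tN)^{-1}\bigr).
\]
Since $X$ is block diagonal and $K$ has zero diagonal blocks, $\tr N=0$. Since $\|N\|\le\|K\|$, the expression is at most $-t\tr(KXKX)/(1+\|K\|)$. Finally, $Y^\eta\ge Y^0$ implies $X^\eta\ge X^0$, and $\tr(KXKX)$ is monotone in $X\ge0$.
\end{proof}

\begin{lemma}\label{second}
If $(T,o)$ has an expanding field with factor $\rho$, then $\Theta_t>0$ whenever $t^2\rho>1$.
\end{lemma}

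\begin{proof}
Choose $\epsilon>0$ with $1+\epsilon S\le t^2\rho$. Fix $v\ne o$ and write $e=e(v)$. Let $Y$ be the block diagonal operator at $v$ which equals $\epsilon\Xi_f$ on each child $f$ of $e$ and vanishes on $\bar e$. The norm of a positive block operator is at most the sum of the norms of its diagonal blocks. Hence $\|Y^{1/2}Q_vY^{1/2}\|\le\epsilon S$. By (\ref{wood}) and (\ref{field}), the $(\bar e,\bar e)$ block of $(Q_v^{-1}+Y)^{-1}$ is $I-F$, where
\[
F\ge\frac{\epsilon t^2}{1+\epsilon S}\sum_fK(\bar e,f)\,\Xi_f\,K(f,\bar e)\ge\epsilon\,\Xi_e .
\]
As $(I-F)^{-1}\ge I+F$, formula (\ref{schur}) gives
\[
q_v(\varphi)\ge\epsilon\langle\Xi_e\varphi(e),\varphi(e)\rangle-\epsilon\sum_f\langle\Xi_f\varphi(f),\varphi(f)\rangle .
\]
For finitely supported $\varphi$, these inequalities telescope over each branch at the root. Thus $Y_e^0\ge\epsilon\Xi_e$ for every $e\in E_o$. It follows that $X^0$ dominates a positive multiple of $\bigoplus_{e\in E_o}\Xi_e$, and (\ref{split}) gives the assertion.
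\end{proof}

\begin{proof}[Proof of Theorem \ref{det}]
Fix $\eta>0$. For $x\ge0$ put
\[
\psi(x)=\log\frac{x+\eta}{1+\eta}+\frac{\eta(x-1)}{1+\eta}.
\]
Then $\psi(1)=0$. Moreover $\psi(x)\ge\log x$, because $\log x-\log(x+\eta)$ is concave and so lies below its tangent at $1$. Extend $\psi$ to a $C^1$ function on $\mathbb R$ with $\psi(x)\ge\log|x|$.

On a finite graph $M_t-I$ is of trace class, and
\[
\log|\det M_1|\le\tr\psi(M_1)=\int_0^1\tr\Bigl(\psi'(M_t)\frac{dM_t}{dt}\Bigr)dt .
\]
The equality is clear for polynomials vanishing at $1$, and extends to $\psi$ by $C^1$ approximation. Since $dM_t/dt=-R^*Q^{-1}KQ^{-1}R$, Lemma \ref{bass} yields
\begin{equation}\label{integral}
\log|\det(I-L)|\le\int_0^1\sum_{v\in V}D_t(G,v)\,dt,
\end{equation}
where
\[
D_t(G,v)=\tr(Q_v^{-1}K_v)-\tr\bigl(R_v\psi'(M_t)R_v^*\,Q_v^{-1}K_vQ_v^{-1}\bigr).
\]
We have $|D_t(G,v)|\le C_\eta\deg(v)^2$. If $\psi'$ is replaced by a polynomial within $\epsilon$ of it on $[-1,2/\kappa]$, then $D_t$ becomes local and changes by at most $C\epsilon\deg(v)^2$. By Lemma \ref{local}, the average of $D_t(G_n,v)$ therefore converges to $\mathbb E D_t(T,o)$.

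On the tree $M_t\ge0$, so $\psi'(M_t)=(M_t+\eta)^{-1}+\eta/(1+\eta)$. Lemma \ref{sign} gives
\[
D_t(T,o)\le-\Theta_t+C\eta\deg(o)^2,
\]
with $C$ independent of $\eta$. We apply dominated convergence in (\ref{integral}), and then let $\eta\to0$. This shows that
\[
\limsup_{n\to\infty}\frac1{|V_n|}\log|\det(I-L_n)|\le-\mathbb E\int_0^1\Theta_t\,dt .
\]
The right side is negative by Lemma \ref{second}.
\end{proof}

\section{$\lambda_2$ in terms of the branching number}

This section converts Theorem \ref{det} into the existence of zeros, and proves Theorem \ref{main1}. We begin with a bound which holds for complex parameters. Here $\|\cdot\|_2$ is the Hilbert--Schmidt norm.

\begin{lemma}\label{hs}
For every trace class operator $L$ and every $k\ge1$,
\[
\log|\det(I-L)|\le\sum_{j=1}^{2k-1}|\tr L^j|+2k\|L^k\|_2^2 .
\]
\end{lemma}

\begin{proof}
The Weierstrass factor $W(x)=(1-x)\exp\sum_{j<2k}x^j/j$ satisfies $|W(x)-1|\le|x|^{2k}$ for $|x|\le1$. For $|x|\ge1$, a termwise estimate gives $\log|W(x)|\le2k|x|^{2k}$. So the latter bound holds for all $x$. We sum it over the eigenvalues $x_i$ of $L$, and use Lidskii's theorem and Weyl's inequality $\sum_i|x_i|^{2k}\le\|L^k\|_2^2$.
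\end{proof}

In the next two statements, $f_n\not\equiv0$ are entire functions and $N_n$ are positive numbers. We assume that the functions $u_n=N_n^{-1}\log|f_n|$ are locally uniformly bounded above.

\begin{lemma}\label{continue}
Suppose that $f_n$ has $o(N_n)$ zeros in a bounded domain $\Omega$, and that $u_n$ converges in $L^1(U)$ for some disc $U\subset\Omega$. Then the limit extends to a harmonic function $h$ on $\Omega$, and $\int_\Sigma u_n\to\int_\Sigma h$ for every compact interval $\Sigma\subset\Omega\cap\mathbb R$.
\end{lemma}

\begin{proof}
Put $p_n(z)=N_n^{-1}\sum_\zeta\log|z-\zeta|$, the sum being over the zeros of $f_n$ in $\Omega$. The norms of $\log|z-\zeta|$ in $L^1(\Omega)$ and in $L^1(\Sigma)$ are bounded uniformly in $\zeta\in\Omega$. Hence $p_n\to0$ in both spaces. The functions $h_n=u_n-p_n$ are harmonic on $\Omega$. By the mean value property, they are locally uniformly bounded above. They converge in $L^1(U)$. By Harnack's theorem and the identity theorem, they converge locally uniformly on $\Omega$.
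\end{proof}

\begin{proposition}\label{zeros}
Let $\Delta$ be an open disc with centre $z_0$, and let $\Sigma\subset\mathbb R$ be a compact interval of positive length. Suppose that $u_n(z_0)\to0$, that $\limsup u_n\le0$ at every point of $\Delta$, and that $\limsup u_n<0$ at every point of $\Sigma$. If a bounded domain $\Omega$ contains $\Sigma$ and meets $\Delta$, then the number of zeros of $f_n$ in $\Omega$ is not $o(N_n)$.
\end{proposition}

\begin{proof}
By dominated convergence, $\int_\Delta\max(u_n,0)\to0$. By subharmonicity, the mean of $u_n$ over $\Delta$ is at least $u_n(z_0)$. Hence $u_n\to0$ in $L^1(\Delta)$. If there were $o(N_n)$ zeros in $\Omega$, Lemma \ref{continue} would give $\int_\Sigma u_n\to0$. On the other hand, Fatou's lemma gives $\limsup\int_\Sigma u_n<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We may assume that $\varepsilon<\sqrt\beta-1$. Suppose that there is no such $c$. Since convergence is metrizable, a diagonal argument gives a sequence $G_n$ converging to $(T,o)$ which has only $o(|V_n|)$ eigenvalues in the open $\varepsilon$-neighbourhood of $[\sqrt\beta,\sqrt\omega]$. Let $\Omega$ be the image of this neighbourhood under $z\mapsto1/z$. We will contradict Proposition \ref{zeros} for $f_n(z)=\det(I-zB_n)$ and $N_n=|V_n|$.

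Lemma \ref{local} shows that
\[
|V_n|^{-1}\tr B_n^j\to0,\qquad|V_n|^{-1}\|B_n^k\|_2^2\to\mathbb E|S_{k+1}| .
\]
By Lemma \ref{hs}, the functions $u_n$ are locally uniformly bounded above, and
\[
\limsup_{n\to\infty}u_n(z)\le2k|z|^{2k}\,\mathbb E|S_{k+1}|\qquad(k\ge1).
\]
Hence $\limsup u_n\le0$ on the disc $\Delta=\{|z|<\omega^{-1/2}\}$, which meets $\Omega$. Also $u_n(0)=0$.

Next let $\beta^{-1/2}<z<1$, and choose $\rho$ with $z^{-2}<\rho<\beta$. With positive probability, $T$ carries a non-zero flow $\theta\ge0$, directed away from $o$, with $\theta(e)\le\rho^{-|e|}$. Such a flow tends to zero along every ray, so at some vertex $v$ it is positive on two outgoing edges. Put $\Xi_e=\rho^{|e|}\theta(e)$ on the two branches beginning with these edges, and $\Xi_e=0$ on all other edges directed away from $v$. Then $\sum_f\Xi_f=\rho\,\Xi_e\le\rho$, the sum being over the children of $e$. Thus $\Xi$ is an expanding field on $(T,v)$ for the weight $K(a,a)=z$, with factor $z^2\rho>1$.

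A local limit of finite graphs is unimodular. So a property which holds at some vertex with positive probability also holds at the root with positive probability (\cite[Lemma 2.3]{AL}). Theorem \ref{det} now gives $\limsup u_n(z)<0$. Since $\Omega$ contains a subinterval of $(\beta^{-1/2},1)$, we have reached a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{er}]
The graphs $G(n,\alpha/n)$ converge in probability, in our sense, to the Galton--Watson tree with Poisson offspring of mean $\alpha$. For this tree $\mathbb E|S_k|=\alpha^k$, and $\br(T)=\alpha$ almost surely on survival (\cite[Corollary 5.10]{LP}). Thus $\beta=\omega=\alpha$. Every subsequence has a further subsequence along which the convergence is almost sure, and Theorem \ref{main1} applies along it. This proves the first assertion. The second follows from it and Theorem \ref{blm}.
\end{proof}

\begin{remark}
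The first assertion uses only the local limit. It therefore also holds for the stochastic block models of \cite{BLM}, in which all communities have mean degree $\alpha$.
\end{remark}

\section{Generalization to coverings of graphs and surfaces}

We first describe the two cases of Theorem \ref{main2} in common terms. In case (b), there are open discs $D_a$ with disjoint closures, real centres $z_a$ and radii $r_a$. There are also generators $g_a=g_{\bar a}^{-1}$ of $\Gamma$ such that $g_a$ maps the exterior of $D_{\bar a}$ onto $D_a$. We identify $X$, combinatorially, with the graph having one vertex and directed edges $a$. A covering is then a finite right $\Gamma$-set $V$, viewed as a covering graph with an edge $(v,a)$ from $v$ to $vg_a$. In both cases, we label the edges of a covering by their images in $X$.

From now on all paths are non-backtracking, and $|w|$ is the number of edges of $w$. A \emph{cycle} is a based closed path $\gamma$ such that $\gamma\gamma$ is also a path. It determines a closed geodesic, of length $\ell(\gamma)$. We write $\Fix_G(\gamma)$ for the number of its closed lifts to $G$. In case (a), let $d(w)$ be the length of a path $w$. In case (b), let $d(w)$ be the hyperbolic displacement of a fixed base point under the product of the generators along $w$. Then $d$ is subadditive and invariant under reversal. Moreover, $d(w)\ge|w|/C-C$ for all paths, and $|d(\gamma)-\ell(\gamma)|\le C$ for all cycles.

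In case (a), let $\mathcal L_s=JK$ with $K(e,f)=e^{-s(\ell(e)+\ell(f))/2}$. In case (b), let $\mathcal L_s$ be the transfer operator
\begin{equation}\label{transfer}
(\mathcal L_sF)_v(y)=\sum_{a\ne\bar b}g_a'(y)^s\,F_{vg_a^{-1}}(g_ay)\qquad(v\in V,\ y\in D_b),
\end{equation}
acting on $V$-tuples of functions in the Bergman space of $\bigcup_aD_a$. We use the following standard facts. In case (a) they follow from the Perron--Frobenius theorem. For case (b), see \cite{Bow}, \cite[Chapter 15]{Bo} and \cite{MN}. The constants $C(s)$ are locally bounded in $s\in\mathbb C$.

\begin{itemize}
\item[(F1)] For a covering $G$ of degree $n$, we have $\|\mathcal L_s\|_1\le C(s)n$ and $Z_G(s)=\det(I-\mathcal L_s)$. The blocks of $\mathcal L_s^k$ are sums over paths $w$ in $G$ with $k+1$ edges. The term for $w$ depends only on its image in $X$, and has Hilbert--Schmidt norm at most $C(s)e^{-d(w)\re s}$.
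\item[(F2)] We have $\tr\mathcal L_s^k=\sum_{|\gamma|=k}\Fix_G(\gamma)\chi(\gamma)e^{-s\ell(\gamma)}$, the sum being over cycles of $X$. Here $\chi=1$ in case (a), and $\chi=(1-e^{-\ell})^{-1}$ in case (b). For $\re s>\delta$, $\log Z_G(s)=-\sum_k\tr\mathcal L_s^k/k$, and the resulting sum over cycles converges absolutely.
\item[(F3)] There is a shift invariant probability measure $m$ on the infinite paths of $X$ such that $C^{-1}\le m[w]e^{\delta d(w)}\le C$ for every cylinder $[w]$.
\item[(F4)] For $0<\sigma<\delta$, the operator $\mathcal L_\sigma$ of $X$ has leading eigenvalue $\rho>1$. In case (a) it has a positive eigenvector. In case (b) there is a probability measure $\mu$ of full support on the limit set $\Lambda$ with $\mathcal L_\sigma^*\mu=\rho\mu$.
\end{itemize}

\begin{proposition}\label{weights}
For every real $s\in(0,\delta/2)$ there are weights as in Section 2, satisfying (\ref{gram}), such that $|\det(I-L)|=|Z_G(s)|$ for every finite covering $G$. For these weights, the universal covering tree has an expanding field at every root.
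\end{proposition}

\begin{proof}
In case (a) we use the weights defining $\mathcal L_s$. With $x_e=e^{-s\ell(e)/2}<1$, we have $I+K_v={\rm diag}(1-x_e^2)+xx^*$, which gives (\ref{gram}). A positive eigenvector of $\mathcal L_{2s}$ on $X$ lifts to an expanding field, by (F4).

We turn to case (b). Put $I_a=D_a\cap\mathbb R$, and define
\[
D(x,y)=\begin{cases}r_a-(x-z_a)(y-z_a)/r_a&(x,y\in I_a),\\|x-y|&(x\in I_a,\ y\in I_b,\ a\ne b).\end{cases}
\]
For $x\in I_a$, let $\nu_x$ be the harmonic measure of $\partial D_a$ seen from $x$. Then $\int\log|\zeta-\xi|\,d\nu_x(\zeta)=\log|x-\xi|$ for $\xi\notin D_a$. For $\xi\in\partial D_a$ we also have $|x-\xi|=|r_a-(x-z_a)(\xi-z_a)/r_a|$. Therefore, in all cases,
\[
\iint\log|\zeta-\xi|\,d\nu_x(\zeta)\,d\nu_y(\xi)=\log D(x,y).
\]
Logarithmic energy is non-negative on compactly supported signed measures of finite energy and total mass zero. So $\log D$ is conditionally negative definite. By Schoenberg's theorem (\cite[Chapter 3]{BCR}), the kernel $D^{-2s}$ is positive definite on $\bigcup_aI_a$.

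Let $H_a$ be the Hilbert space with reproducing kernel $D^{-2s}$ on $I_a$, and let $k_x$ be its kernel vectors. It consists of holomorphic functions on $D_a$. The monomials $(x-z_a)^i$ form an orthogonal basis, with squared norms $r_a^{2s+2i}\,i!/(2s)_i$, where $(2s)_i$ is the rising factorial. For $a\ne b$, define $K(a,b):H_b\to H_a$ by
\[
\langle K(a,b)k_y,k_x\rangle=|x-y|^{-2s}.
\]
Positive definiteness shows that these operators are bounded and that $I+K\ge0$ on $\bigoplus_aH_a$.

Repeat this construction with concentric discs of radii $r_a/\vartheta$, where $\vartheta<1$ is so close to $1$ that their closures are disjoint. We obtain spaces $H_a'$ and an operator $K'\ge-I$. The map $P:k_x\mapsto k_x'$ is adjoint to the restriction $H_a'\to H_a$, so it has singular values $\vartheta^{s+i}$ $(i\ge0)$ on each $H_a$. Since $K=P^*K'P$, the operator $K$ is of trace class and $K\ge-\vartheta^{2s}I$. This is (\ref{gram}).

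Let $\iota_a(y)=z_a+r_a^2/(y-z_a)$. For $x\in I_a$ and $y\in I_b$ with $b\ne a$, we have $D(x,\iota_ay)=|x-y|\,|\iota_a'(y)|^{1/2}$. Hence
\[
K(a,b)k_y=|\iota_a'(y)|^sk_{\iota_ay}.
\]
The real M\"obius map $j_a=g_{\bar a}\iota_a$ sends $D_a$ onto $D_{\bar a}$, and so
\[
D(j_ax,j_ay)=|j_a'(x)j_a'(y)|^{1/2}D(x,y)\qquad(x,y\in I_a).
\]
Thus $J_ak_x=|j_a'(x)|^sk_{j_ax}$ defines a unitary operator from $H_a$ to $H_{\bar a}$. As $g_{\bar a}$ conjugates $\iota_a$ to $\iota_{\bar a}$, we have $J_{\bar a}J_a=I$. We identify $H_a$ with $H_{\bar a}$ by $J_a$. Combining the formulas, we obtain
\begin{equation}\label{push}
J_{\bar a}K(\bar a,b)k_y=g_a'(y)^sk_{g_ay}\qquad(y\in I_b,\ b\ne\bar a).
\end{equation}

It follows that the adjoint of $L=JK$ is given by formula (\ref{transfer}), acting on $V$-tuples in $\bigoplus_aH_a$. This formula maps holomorphic functions on the discs to functions holomorphic near their closures. So the generalized eigenspaces for non-zero eigenvalues are the same as on the Bergman space. Therefore $|\det(I-L)|=|Z_G(s)|$.

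Finally, take $\mu$ from (F4) with $\sigma=2s$. To every edge with label $a$ we assign
\[
\Xi_a=\int_{\Lambda\cap I_a}\langle\,\cdot\,,k_y\rangle k_y\,d\mu(y).
\]
By (\ref{push}) and $\mathcal L_{2s}^*\mu=\rho\mu$, the first inequality in (\ref{field}) holds with equality. The second holds because there are finitely many labels. For $a\ne b$,
\[
\tr\bigl(K(a,b)\Xi_bK(b,a)\Xi_a\bigr)=\int_{I_a}\int_{I_b}|x-y|^{-4s}\,d\mu(y)\,d\mu(x)>0,
\]
which gives (\ref{split}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} (2)]
By a diagonal argument, it suffices to show that no tree-like sequence $G_j$ has $o(n_j)$ zeros in $\Omega=\{|s-\delta/2|<\varepsilon\}$. Put $u_j=n_j^{-1}\log|Z_{G_j}|$. These functions are locally uniformly bounded above, by (F1). By (F2), we have $u_j(\delta+1)\to0$ and $\tr\mathcal L_s^k=o(n_j)$ for every $k$.

Let $\sigma=\re s>\delta/2$. For fixed $k$, only $o(n_j)$ blocks of $\mathcal L_s^k$ involve more than one path. By (F1) and (F3),
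\[
\limsup_{j\to\infty}\frac{\|\mathcal L_s^k\|_2^2}{n_j}\le C'(s)\sum_{|w|=k+1}m[w]\,e^{-(2\sigma-\delta)d(w)},
\]
where the sum is over paths in $X$. The right side decays exponentially in $k$. Lemma \ref{hs} then gives $\limsup u_j(s)\le0$. In particular, this holds on the disc $\Delta$ with centre $\delta+1$ and radius $1+\delta/2$, which meets $\Omega$.

The labelled graphs $G_j$ converge to the universal covering tree, rooted above a uniformly chosen vertex of $X$. By Proposition \ref{weights} and Theorem \ref{det}, $\limsup u_j(s)<0$ for every $s\in(0,\delta/2)$. Proposition \ref{zeros} completes the proof.
\end{proof}

It remains to treat coverings with many short cycles. Here we use recurrence, in the spirit of the lower bounds for invariant random subgroups in \cite{AGV,GL}.

\begin{lemma}\label{diverge}
Let $G_j$ be coverings of degrees $n_j$ such that $p(\gamma)=\lim_j\Fix_{G_j}(\gamma)/n_j$ exists for every cycle $\gamma$. If $p$ is not identically zero, then $\sum_\gamma p(\gamma)e^{-\delta\ell(\gamma)/2}=\infty$.
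\end{lemma}

\begin{proof}
Let $p(\gamma_0)>0$. After a cyclic shift, $\gamma_0$ is based at a vertex of degree at least $3$. Let $a$ and $b$ be its first and last edges, and choose an edge $e\ne a,\bar b$ starting at that vertex. Then $\bar e\gamma_0e$ is a path. For every path $w$ which begins with $e$ and ends with $\bar e$, the concatenation $\gamma_w=\gamma_0w\gamma_0\bar w$ is a cycle. The map $w\mapsto\gamma_w$ is injective. By (F3) and the subadditivity of $d$, we have $m[w]\le Ce^{-\delta\ell(\gamma_w)/2}$.

Choose an infinite path in $X$ according to $m$, and then one of its $n_j$ lifts uniformly. The resulting measure $m_j$ is invariant under the shift $\tau$. Let $A$ be the event that the path begins with a lift of $\bar e\gamma_0e$ in which $\gamma_0$ closes up. Then $m_j(A)\ge c_0$ for all large $j$, where $c_0>0$ is a constant. The Cauchy--Schwarz inequality, applied to $\sum_{k<N}{\bf 1}_A\circ\tau^k$, gives
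\[
\sum_{k=0}^{N-1}m_j(A\cap\tau^{-k}A)\ge Nc_0^2/2 .
\]
Let $k\ge|\gamma_0|+2$. A path in $A\cap\tau^{-k}A$ begins with a lift of $\bar e\gamma_0w\gamma_0e$, where $|w|=k-|\gamma_0|$ and both copies of $\gamma_0$ close up. This gives a closed lift of $\gamma_w$. Hence
\[
\sum_{|w|\le N}m[w]\,\frac{\Fix_{G_j}(\gamma_w)}{n_j}\ge Nc_0^2/2-|\gamma_0|-2 .
\]
Letting $j\to\infty$ and then $N\to\infty$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} (1)]
Let $\Omega$ be the open $\varepsilon$-neighbourhood of $[\delta/2,\delta]$. Suppose that there are coverings $G_j$ with $o(n_j)$ zeros in $\Omega$. Passing to a subsequence, we may assume that the limits $p(\gamma)$ exist. By part (2), $p$ is not identically zero.

By (F2), the functions $n_j^{-1}\log|Z_{G_j}|$ converge locally uniformly on $\{\re s>\delta\}$ to $-\re F$, where
\[
F(s)=\sum_\gamma\frac{p(\gamma)\chi(\gamma)}{|\gamma|}\,e^{-s\ell(\gamma)} .
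\]
Lemma \ref{continue} extends $\re F$ harmonically to $\Omega$. Since $\Omega$ is convex, $F$ extends holomorphically to $\Omega$. By Landau's theorem, a Dirichlet series with non-negative coefficients is singular at its abscissa of convergence. Hence the series for $F$ converges at some real $\sigma<\delta/2$. Since $\chi\ge1$ and $|\gamma|=O(\ell(\gamma))$, this contradicts Lemma \ref{diverge}.
\end{proof}

\begin{thebibliography}{EKPS00}

\bibitem[AGV16]{AGV}
M.~Ab\'ert, Y.~Glasner and B.~Vir\'ag, \emph{The measurable Kesten theorem}, Ann. Probab. \textbf{44} (2016), 1601--1646.

\bibitem[AL07]{AL}
D.~Aldous and R.~Lyons, \emph{Processes on unimodular random networks}, Electron. J. Probab. \textbf{12} (2007), 1454--1508.

\bibitem[AFH15]{AFH}
O.~Angel, J.~Friedman and S.~Hoory, \emph{The non-backtracking spectrum of the universal cover of a graph}, Trans. Amer. Math. Soc. \textbf{367} (2015), 4287--4318.

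\bibitem[BCR84]{BCR}
C.~Berg, J.~P.~R. Christensen and P.~Ressel, \emph{Harmonic analysis on semigroups}, Springer, 1984.

\bibitem[Bor20]{Bor}
C.~Bordenave, \emph{A new proof of Friedman's second eigenvalue theorem and its extension to random lifts}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020), 1393--1439.

\bibitem[BLM18]{BLM}
C.~Bordenave, M.~Lelarge and L.~Massouli\'e, \emph{Nonbacktracking spectrum of random graphs: community detection and nonregular Ramanujan graphs}, Ann. Probab. \textbf{46} (2018), 1--71.

\bibitem[Bor16]{Bo}
D.~Borthwick, \emph{Spectral theory of infinite-area hyperbolic surfaces}, 2nd ed., Birkh\"auser, 2016.

\bibitem[Bow79]{Bow}
R.~Bowen, \emph{Hausdorff dimension of quasi-circles}, Publ. Math. IH\'ES \textbf{50} (1979), 11--25.

\bibitem[CMN24]{CMN}
I.~Calder\'on, M.~Magee and F.~Naud, \emph{Spectral gap for random Schottky surfaces}, preprint, 2024.

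\bibitem[EKPS00]{EKPS}
W.~Evans, C.~Kenyon, Y.~Peres and L.~J. Schulman, \emph{Broadcasting on trees and the Ising model}, Ann. Appl. Probab. \textbf{10} (2000), 410--433.

\bibitem[GL19]{GL}
I.~Gekhtman and A.~Levit, \emph{Critical exponents of invariant random subgroups in negative curvature}, Geom. Funct. Anal. \textbf{29} (2019), 411--439.

\bibitem[Gre95]{Gre}
Y.~Greenberg, \emph{On the spectrum of graphs and their universal covering}, Ph.D. thesis, Hebrew University of Jerusalem, 1995.

\bibitem[JM20]{JM}
J.~Jaerisch and K.~Matsuzaki, \emph{Weighted cogrowth formula for free groups}, Groups Geom. Dyn. \textbf{14} (2020), 349--368.

\bibitem[JN12]{JN}
D.~Jakobson and F.~Naud, \emph{On the critical line of convex co-compact hyperbolic surfaces}, Geom. Funct. Anal. \textbf{22} (2012), 352--368.

\bibitem[JNS20]{JNS}
D.~Jakobson, F.~Naud and L.~Soares, \emph{Large degree covers and sharp resonances of hyperbolic surfaces}, Ann. Inst. Fourier \textbf{70} (2020), 523--596.

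\bibitem[K+13]{K+}
F.~Krzakala, C.~Moore, E.~Mossel, J.~Neeman, A.~Sly, L.~Zdeborov\'a and P.~Zhang, \emph{Spectral redemption in clustering sparse networks}, Proc. Natl. Acad. Sci. USA \textbf{110} (2013), 20935--20940.

\bibitem[Lyo05]{Lyo}
R.~Lyons, \emph{Asymptotic enumeration of spanning trees}, Combin. Probab. Comput. \textbf{14} (2005), 491--522.

\bibitem[LP16]{LP}
R.~Lyons and Y.~Peres, \emph{Probability on trees and networks}, Cambridge University Press, 2016.

\bibitem[MN20]{MN}
M.~Magee and F.~Naud, \emph{Explicit spectral gaps for random covers of Riemann surfaces}, Publ. Math. IH\'ES \textbf{132} (2020), 137--179.

\bibitem[SKZ14a]{SKZa}
A.~Saade, F.~Krzakala and L.~Zdeborov\'a, \emph{Spectral density of the non-backtracking operator on random graphs}, Europhys. Lett. \textbf{107} (2014), 50005.

\bibitem[SKZ14b]{SKZb}
A.~Saade, F.~Krzakala and L.~Zdeborov\'a, \emph{Spectral clustering of graphs with the Bethe Hessian}, Adv. Neural Inf. Process. Syst. \textbf{27} (2014).

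\bibitem[WF09]{WF}
Y.~Watanabe and K.~Fukumizu, \emph{Graph zeta function in the Bethe free energy and loopy belief propagation}, Adv. Neural Inf. Process. Syst. \textbf{22} (2009).

\end{thebibliography}
\end{document}
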